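\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newcommand{\ep}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\G}{{\rm G}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Exact averaging of the cosmological Higgs background\\ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
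The oscillating background of the Higgs scalar-tensor theory with $\Lambda>0$ is
treated with full backreaction and without symmetry. The reference spacetime is
any spatially compact, asymptotically de~Sitter universe with irrotational dust
and radiation. For large Higgs mass $M$ the solutions exist for all future time,
and the fast phase can be separated from the slow evolution exactly and
uniquely. The solutions have an expansion to all orders in $1/M$, valid with all
derivatives up to future infinity. The averaged metric has a smooth conformal
boundary. Its effective Einstein equations are derived through order $1/M^2$,
with an error that decays like the density. Without radiation the real scalar
field has an exactly conserved particle current.

\begin{description}
\item[Keywords:] Higgs scalar-tensor theory; induced gravity; inhomogeneous
cosmological solutions; averaging; scalar dark matter
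\end{description}

\section{Introduction}

In the theory of Brans and Dicke \cite{bd} a scalar field sets the strength of
gravity. Zee \cite{zee} proposed that this field be a Higgs field. Dehnen and
Frommert \cite{df} and van der Bij \cite{vdb} found that the Higgs field of the
Standard Model, used in this way, decouples from matter except through gravity.
An excitation of it then survives as a rapidly oscillating cosmological
background.

Frommert, Schoor, and Dehnen \cite{fsd} studied this background on prescribed
Friedmann metrics. They obtained the approximation
$\xi\propto a^{-3/2}\cos M(t-t_0)$ and averaged the field equations over one
period. The resulting effective Einstein equations were intended for
inhomogeneous systems, but the response of the metric to the oscillation was
left out and the error was not estimated.

That a coherent oscillation resembles cold matter was known from Turner
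\cite{turner} and, in this theory, from Cervantes-Cota and Dehnen \cite{cd}. For
homogeneous models there are now rigorous asymptotics and averaging theorems
\cite{rendall07,fhj}. The recent theorem of Leon, Kozak, and Michea \cite{lkm}
has an error of first order in the Hubble rate. For inhomogeneous fields,
Gon\c calves and Moss \cite{gm} derived the dust limit formally in spherical
symmetry. Salehian and collaborators \cite{snk,szakn} computed formal higher
corrections for perturbed Friedmann models, and Salvi \cite{salvi} proved a
fluid limit without gravity.

For the full Einstein equations, Ringstr\"om \cite{ring} proved future stability
for a fixed potential with a positive nondegenerate minimum. Friedrich
\cite{fr15} obtained smoothness at infinity for the special mass
$M^2=2\Lambda/3$, and dust was treated in \cite{hs,fr17}. The closest result
uniform in the mass is that of LeFloch and Ma \cite{lm} for the related $f(R)$
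theories. They prove global convergence to general relativity near Minkowski
space, for well-prepared data in which the energy of the heavy scalar tends to
zero.

Here the energy of the oscillation stays finite as $M\to\infty$, and the geometry
need not be close to a symmetric one. We show that each solution lies on a unique
circle of exact solutions, labelled by the phase of the oscillation. Averaging
over this circle needs no window function and no truncation. The circle has an
expansion to every order in $1/M$, uniformly up to future infinity
(Theorem~\ref{th1}). From this we derive effective Einstein equations with error
bounds (Theorem~\ref{th2}), which extend and correct those of \cite{fsd}.

Several tools are adapted from earlier work. The hyperbolic reduction in a
parallel geodesic frame is a variant of that of Fournodavlos and Smulevici
\cite{fs}, with an auxiliary vector as in \cite{blp}. Expanding at infinity and
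correcting the series to a solution is familiar from the vacuum case
\cite{star,rendall04,hintz}. The phase is made an independent variable as in
two-scale methods \cite{cclm}, and the conserved current is an instance of
Hayes' wave action \cite{hayes}.

\section{Inhomogeneous cosmology in the Higgs scalar-tensor theory}

The field equations of \cite{fsd} follow from the action\footnote{We use $c=1$
and the signature $(-+++)$, and $M$ is measured as a frequency. The letters $i,j$
are spatial coordinate indices and $a,b,c,d$ are orthonormal frame indices. A dot
denotes the time derivative.}
\[
\frac1{16\pi\G}\int\Big[(1+\xi)R_J-2\Lambda
-\frac{2\pi}{\alpha}\frac{\p_\mu\xi\,\p^\mu\xi}{1+\xi}
-\frac{M^2}{\beta^2}\xi^2\Big]\sqrt{-g_J}\,d^4x+S_{\rm matter},
\qquad \beta^{-2}=\frac32+\frac{2\pi}\alpha ,
\]
in which particle masses are proportional to $\sqrt{1+\xi}$. Put
\begin{equation}
\xi_*=\frac{2\beta^2\Lambda}{M^2},\qquad 1+\xi=(1+\xi_*)e^{\beta\phi},\qquad
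g=e^{\beta\phi}g_J,\qquad \G_*=\frac{\G}{1+\xi_*}.
\end{equation}
Dust and radiation are minimally coupled to $g$. We assume $\Lambda>0$ and choose
units with $8\pi\G_*=1$ and $\Lambda=3$. The field equations become
\begin{equation}\label{field}
G_{\mu\nu}+3g_{\mu\nu}=T_{\mu\nu}:=\p_\mu\phi\,\p_\nu\phi+Lg_{\mu\nu}+T^m_{\mu\nu},
\qquad \Box\phi=M^2P'(\phi),
\end{equation}
where
\[
L=-\tfrac12\p_\mu\phi\,\p^\mu\phi-M^2P(\phi),\qquad
P(\phi)=\frac{(1-e^{-\beta\phi})^2}{2\beta^2}.
\]
We shall use only that $P$ is a fixed smooth function with
\[
P=\tfrac12\phi^2+\tfrac16P_3\phi^3+\tfrac1{24}P_4\phi^4+O(\phi^5),
\]
so free fields and axions are included. For the Higgs field, $P_3=-3\beta$ and
$P_4=7\beta^2$.

Let $\Sigma$ be a closed oriented three-manifold. It is parallelizable, so all
frames can be chosen globally. We use Gaussian coordinates,
\[
g=-dt^2+h,\qquad k=\tfrac12\dot h,\qquad \Theta=\tr k .
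\]
The matter tensor $T^m$ has two separately conserved parts. One is dust of
density $\rho_d\ge0$ and velocity $\p_t$. The other is a radiation fluid of
density $\rho_r>0$, pressure $\rho_r/3$ and arbitrary velocity $y^\mu$. Either
part may be absent. We abbreviate
\begin{equation}
\omega=\sqrt{M^2-9/4},\qquad \ep=1/\omega,\qquad \s=e^{-t/2}.
\end{equation}

\subsection{The initial data}\label{data}

At $t=0$ we prescribe $h,k,\rho_d,\rho_r,y$ and a complex function $\psi$, all
smooth in $(x,\ep)\in\Sigma\times[0,\ep_0]$. We set
\[
\phi=\ep\re\psi,\qquad \dot\phi+\tfrac32\phi=\im\psi,
\]
and require the Einstein constraints for $\ep>0$. At $\ep=0$ these reduce to the
constraints for radiation and dust of density $\rho_d+\frac12|\psi|^2$, with no
scalar field. The development of those limiting data is called the
\emph{reference spacetime}. We assume that it is asymptotically de~Sitter in the
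following sense.

\begin{quote}
(A) The reference spacetime exists for all $t\ge0$ in Gaussian coordinates, and
$e^{-2t}h$ stays uniformly positive. The quantities $e^{3t/2}\p_t(e^{-2t}h)$,
$\ln(e^{4t}\rho_r)$ and $e^ty^i$ are bounded with all spatial derivatives.
\end{quote}

No smallness is assumed. Condition (A) holds for every spatially compact
Friedmann model with this matter that expands without bound. We shall see that it
is an open condition.

Admissible data are easy to find. Take any spacetime obeying (A), and split its
initial dust density as $\rho_d+\frac12f^2$ with $f$ real and smooth. Then
$\psi=if$ solves the constraints exactly for every $\ep$, with $h$ and $k$
unchanged.

\subsection{The evolution equations}

Let $e_a$ be an orthonormal frame of $h$ that is parallel along $\p_t$. Write the
connection of $h$ as $D_ae_b=\varepsilon_{bcd}n_{ad}e_c$. Then
\begin{equation}\label{frame}
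\dot e_a=-k_{ab}e_b,\qquad
\dot n_{ab}=-k_{ac}n_{cb}+\varepsilon_{bcd}D_ck_{ad}.
\end{equation}
The Einstein tensor of $h$ is
${}^{(3)}G_{ab}=\sym(\varepsilon_{acd}e_cn_{db})+n*n$, where $*$ denotes a
bilinear expression with constant coefficients. Put
$\ell_a=\varepsilon_{abc}n_{bc}$ and
\[
\mathcal K_{ab}=\dot k_{ab}+\Theta k_{ab}-\tfrac12(\Theta^2-|k|^2)\delta_{ab}
+{}^{(3)}G_{ab}.
\]
The Codazzi equation $G_{0a}=D_bk_{ab}-D_a\Theta$ and the Gauss and Raychaudhuri
equations give the identities
\begin{equation}\label{ident}
\begin{aligned}
\dot\ell_a&=-\varepsilon_{abc}k_{bd}n_{dc}-G_{0a},\\
\mathcal K_{ab}&=G_{ab}-\tfrac12(G_{00}+G_{cc})\delta_{ab},\\
\dot\Theta&=-|k|^2-\tfrac12(G_{00}+G_{cc}).
\end{aligned}
\end{equation}

We now regard $e$, $n$ and the symmetric matrix $k$ as independent unknowns, and
form $D$ and ${}^{(3)}G$ from $e$ and $n$. We add unknowns $\zeta_a,q,\phi_a$,
which are to equal $\ell_a$, $\Theta-3$, $e_a\phi$. With $Z=\zeta-\ell$ and
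$z=q-\Theta+3$, the \emph{reduced system} consists of \eqref{frame}, the
equations of the two fluids, and
\begin{equation}\label{red}
\begin{aligned}
\dot\zeta_a&=-\varepsilon_{abc}k_{bd}n_{dc}-T_{0a}-k_{ab}Z_b,\\
\mathcal K_{ab}&=T_{ab}-\tfrac12(T_{00}+T_{cc})\delta_{ab}
 +D_{(a}Z_{b)}+(z-\dv Z)\delta_{ab},\\
\dot q&=-2q-|k-\delta|^2-\tfrac12(T_{00}+T_{cc}),\\
\ddot\phi&=-\Theta\dot\phi+D_a\phi_a-M^2P'(\phi),\\
\dot\phi_a&=e_a(\dot\phi+\tfrac32\phi)-\tfrac32\phi_a-k_{ab}\phi_b .
\end{aligned}
\end{equation}
Here $T_{\mu\nu}$ is formed with $\phi_a$. Every solution of \eqref{field} solves
this system.

The expansion and the free oscillation are removed by the ansatz
\begin{equation}\label{scal}
\begin{gathered}
e_a=\s^2E_a,\quad n=\s^2\nu,\quad \zeta=\s^2B,\quad k=\delta+\s^2K,\quad
q=\s^3\chi,\quad \rho_d=\s^6r,\\
\phi=\ep\s^3u,\quad \dot\phi+\tfrac32\phi=\s^3v,\quad \phi_a=\s^3w_a,\quad
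u+iv=\psi e^{-i\theta},\quad\theta=\omega t+\vartheta .
\end{gathered}
\end{equation}
The constant $\vartheta$ is zero for the data of section~\ref{data}. We also put
\begin{gather*}
N_{ab}=\nu_{ab}-\varepsilon_{abc}B_c,\qquad
(\curl N)_{ab}=\varepsilon_{bcd}E_cN_{ad},\qquad
Y=(\ln(\s^{-8}\rho_r),y_a),\\
\Pi=v-\tfrac32\ep u,\qquad \kappa=1+\tfrac94\ep^2,\qquad
P=\phi^2Q_1(\phi),\qquad P'=\phi+\phi^2Q_2(\phi).
\end{gather*}
Since $n_{db}+\varepsilon_{dbc}Z_c=\s^2N_{bd}$, the derivatives of $n$ and $Z$ in
the second line of \eqref{red} combine into a curl. Substitution gives
\begin{equation}\label{sys}
\begin{aligned}
\dot E_a&=-\s^2K_{ab}E_b,\qquad\qquad \dot r=-\s^2r\tr K,\\
\dot\nu&=\s^2(\curl K+K*\nu),\\
\dot B&=\s^2K*(\nu,B)-\s^4\Pi w+\s^6\cR,\\
\dot K+2K&=\s\chi\,\delta+\s^2\big[-\sym\curl N+\nu*(\nu,B)+K*K\big]\\
&\qquad+\s^4\big[w\otimes w-\tfrac12(\Pi^2+|w|^2+r)\delta\big]+\s^6\cR,\\
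\dot\chi+\tfrac12\chi&=-\s|K|^2-\s^3\big[\Pi^2-\kappa u^2Q_1(\phi)+\tfrac12r\big]+\s^5\cR,\\
\dot\psi&=ie^{i\theta}\big[\s^2(E_aw_a+\nu*w-\Pi\tr K)-\s^3\kappa u^2Q_2(\phi)\big],\\
\dot w_a+w_a&=\s^2(E_av-K_{ab}w_b).
\end{aligned}
\end{equation}
Each $\cR$ is a smooth function of $Y$ alone.

The radiation equations are conformally invariant. The metric $\s^4g$ has unit
normal $\s^{-2}\p_t$, frame $E_a$ and connection coefficients $\nu,K$. The
standard symmetric hyperbolic form of the Euler equations in this metric is
\begin{equation}\label{euler}
S(Y)\dot Y=\s^2\big[S^a(Y)E_aY+f(Y,\nu,K)\big],
\end{equation}
with smooth coefficients, $S$ and $S^a$ symmetric, and $S$ positive.

For $U=(E,N,B,K,\chi,\psi,w,r,Y)$, equations \eqref{sys} and \eqref{euler} have
the form
\begin{equation}\label{abs}
\dot U+AU=\s F(\s,\theta,\ep,U,\p_iU).
\end{equation}
The constant diagonal matrix $A$ has the eigenvalues $2,\frac12,1$ on $K,\chi,w$
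and vanishes elsewhere. The function $F$ is smooth, also at $\s=0$ and $\ep=0$.
It is periodic in $\theta$ and affine in $\p_iU$.

The system is symmetric hyperbolic. The pair $(K,N)$ has the Maxwell-type
principal part $(-\sym\curl N,\curl K)$. The pair $(v,w)$ has that of the wave
equation, and $\psi$ differs from $(u,v)$ by a rotation. The equations for
$E,B,\chi,r$ contain no spatial derivatives. The symmetrizer is $S(Y)$ on $Y$
and the identity elsewhere. The large parameter $\omega$ occurs only inside
$\theta$, so spatial differentiation does not produce it.

\subsection{The constraints}\label{constr}

Consider a solution of \eqref{abs} that is bounded with all spatial derivatives,
with $E_a$ uniformly nondegenerate. Let $g$ be the metric defined by its frame,
$n[e]$ the true connection, and $\cE=G+3g-T$. We call
\[
n-n[e],\quad \phi_a-e_a\phi,\quad Z,\quad z,\quad \cH=\cE_{00},\quad \cM_i=\cE_{0i}
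\]
the \emph{defects}. Suppose that they vanish at $t=0$, or that they and their
spatial derivatives decay faster than every exponential. We show that
\eqref{field} then holds.

The first two defects obey homogeneous linear ordinary differential equations in
$t$ with bounded coefficients, so they vanish. Hence the scalar and fluid
equations hold on $g$, and $\nabla^\mu\cE_{\mu\nu}=0$. Write $X_{ij}=\cE_{ij}$.
Comparison of \eqref{red} with \eqref{ident} gives, in coordinate components,
\begin{gather*}
\p_tZ_i=\cM_i,\qquad \dot z=-2z+\tfrac12(\cH+\tr X),\\
X_{ij}-\tfrac12(\cH+\tr X)h_{ij}=D_{(i}Z_{j)}+(z-\dv Z)h_{ij}.
\end{gather*}
Solving the last equation, we find
\[
X_{ij}=D_{(i}Z_{j)}+p\,h_{ij},\qquad p:=\dv Z-\cH-2z,\qquad \cH=\tr X-4p-2z .
\]
Let $\simeq$ denote equality up to terms linear in the undifferentiated
quantities $Z,z,p,\cM,X$, with bounded coefficients built from $k$ and $Dk$. The
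Bianchi identities read $\p_t\cH\simeq\dv\cM$ and $\p_t\cM_j\simeq D^iX_{ij}$.
Moreover $\p_t\dv Z\simeq\dv\cM$, since $k^{ij}D_iZ_j$ contains only
$D_{(i}Z_{j)}$. Thus
\[
\p_t(Z,z,p)\simeq0,\qquad \p_tX_{ij}\simeq D_{(i}\cM_{j)},\qquad
\p_t\cM_j\simeq D^iX_{ij}.
\]
After integration by parts, the energy
$\mathcal Q=\int_\Sigma(|Z|^2+z^2+p^2+|\cM|^2+|X|^2)\,dV_h$ satisfies
$|\dot{\mathcal Q}|\le C\mathcal Q$. Under either hypothesis
$\mathcal Q\equiv0$, which proves \eqref{field}.

\section{The exact solutions}

In this section estimates $O(\cdot)$ include all spatial derivatives and are
uniform in $t\ge0$ and in small $\ep$. For a periodic function of $\theta$ we
write $\av f$ for the mean, $\tilde f=f-\av f$, and $\p_\theta^{-1}\tilde f$ for
the primitive of mean zero.

\subsection{Existence for all time}\label{exist}

Let $V_1,V_2$ solve \eqref{abs} up to errors $f_1,f_2=O(\s)$, and let
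$W=V_1-V_2$. Let $\|\cdot\|_s$, $s\ge3$, be the $H^s(\Sigma)$ norm formed with the
symmetrizer of $V_1$. This symmetrizer commutes with $A$ and has time derivative
$O(\s)$, and $0\le A\le2$. The usual energy and Moser estimates therefore give
\begin{align}
\tfrac d{dt}\|W\|_s&\le C\s\|W\|_s+C\|f_1-f_2\|_s,\label{fw}\\
-\tfrac d{dt}\|W\|_s&\le(2+C\s)\|W\|_s+C\|f_1-f_2\|_s.\label{bw}
\end{align}
The constant depends on $s$, on $\|W\|_3$ and on spatial norms of $V_2$, but not
on $\omega$ or $\vartheta$. The same inequalities hold for the linearized system.
Since $\s$ is integrable, \eqref{bw} implies:
\begin{equation}\label{uniq}
\text{two bounded solutions of \eqref{abs} that differ by $o(\s^4)$ are equal.}
\end{equation}

Consider the averaged system $\dot U+AU=\s\av F_{\ep=0}$. It admits $w=0$. At
$\ep=0$ one has
\[
\av{\Pi^2}=\tfrac12|\psi|^2,\qquad \av{\Pi^2-\tfrac12u^2}=\tfrac14|\psi|^2,\qquad
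\av{ie^{i\theta}v}=\tfrac12\psi,\qquad \av{e^{i\theta}u^2}=0 .
\]
So the averaged system is the reduced system without scalar field, with $r$
replaced by $r+\frac12|\psi|^2$, together with
$\dot\psi=-\frac12\s^2\psi\tr K$. The reference spacetime therefore gives a
solution $U^{(0)}$, in which
\begin{equation}\label{lead}
\s^3\psi^{(0)}(t,x)=\psi^{(0)}(0,x)
\big[\det h^{(0)}(0,x)/\det h^{(0)}(t,x)\big]^{1/4}.
\end{equation}
By (A) we have $K^{(0)}=O(\s)$, and $U^{(0)}$ is bounded with all derivatives.
Conversely, boundedness implies $K=O(\s)$ by \eqref{sys}, and hence (A).
Inequality \eqref{fw} thus shows that (A) is an open condition.

The function
\begin{equation}\label{first}
V=U^{(0)}+\ep\s\,\p_\theta^{-1}\tilde F(\s,\theta,0,U^{(0)},\p_iU^{(0)})
\end{equation}
solves \eqref{abs} up to an error $O(\ep\s)$. Let $U$ be the solution with the
data of section~\ref{data} and vanishing defects. Then $U(0)-V(0)=O(\ep)$. As long
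as $\|U-V\|_3\le1$, inequality \eqref{fw} gives $\|U-V\|_s\le C_s\ep$ for every
$s$. For small $\ep$ the solution therefore exists for all $t\ge0$, and
\begin{equation}\label{close}
U=U^{(0)}+O(\ep).
\end{equation}
The frame stays uniformly nondegenerate by the first equation of \eqref{sys}. By
section~\ref{constr}, $U$ solves \eqref{field}.

For large $t$ the form $k$ is positive, so $dt/d\lambda$ does not increase along a
future directed causal geodesic with affine parameter $\lambda$. Hence $g$ is
future causally geodesically complete.

\subsection{The behaviour at future infinity}\label{infty}

We construct functions $U_l(\theta,x)$, bounded with all derivatives uniformly in
$\ep$, such that
\begin{equation}\label{exp}
U(t,x)=\sum_{j\le l}\s^jU_j(\omega t,x)+O(\s^{l+1/2})\qquad(l=0,1,\dots).
\end{equation}
Let $f_l$ be the Taylor coefficient of $\s^l$ in $\s F$, evaluated on
$\sum_{j<l}\s^jU_j$. We require
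\begin{equation}\label{rec}
(\omega\p_\theta+A-l/2)U_l=f_l .
\end{equation}
On the Fourier mode $e^{im\theta}$ of a component with $A=\lambda$, this means
division by $im\omega+\lambda-l/2$. The divisor has modulus at least $\frac12$
unless $m=0$ and $l=2\lambda$. Suppose for the moment that $\av{f_l}$ vanishes in
these resonant components, and set the resonant mean of $U_l$ provisionally to
zero.

By induction, or by boundedness of $U$ when $l=0$, the remainder $R$ in
\eqref{exp} obeys
\[
R=O(\s^{l-1/2}),\qquad \dot R+AR=O(\s^{l+1/2}).
\]
If $2\lambda>l$, integration from $t=0$ gives $R=O(\s^{l+1/2})$. If $2\lambda<l$,
then $e^{\lambda t}R\to0$, and integration from infinity gives the same bound. If
$2\lambda=l$, then $e^{\lambda t}R$ has a uniformly bounded limit, approached at
the rate $\s^{1/2}$. We take this limit as the resonant mean of $U_l$. This
proves \eqref{exp} at order $l$.

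It remains to check the resonances at $l=0,1,2,4$. A failure would produce terms
$t\s^l$. We use \eqref{sys}, with subscripts denoting the order in $\s$.
\begin{enumerate}
\item[$l=0$:] Here $f_0=0$. So $U_0$ is independent of $\theta$, and
$K_0=\chi_0=w_0=0$.
\item[$l=1$:] It follows that $f_1=0$. The only nonzero component of $U_1$ is
$\chi_1(x)$.
\item[$l=2$:] The source for $w$ is $E_0v_0$, a first harmonic, so its mean
vanishes. Further, $K_2$ is independent of $\theta$, and $E_2$, $N_2$, $B_2$,
$\chi_2$, $\psi_2$ vanish.
\item[$l=3$:] There is no resonance, and $K_3=0$. We have $Q_1(0)=\frac12$ and
$\av{\Pi_0^2}=\frac12\kappa|\psi_0|^2=\kappa\av{u_0^2}$. The equation for $\chi$
therefore gives $\av{\chi_3}=\frac12(\av{\Pi_0^2}+r_0)$.
\item[$l=4$:] By the preceding steps, the first bracket in the equation for $K$
has no term of order $\s^2$. The source for $K$ is thus
$[\chi_3-\frac12(\Pi_0^2+r_0)]\delta$, and its mean vanishes.
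\end{enumerate}
This establishes \eqref{exp} for all $l$. It also shows that $\theta$ enters the
series for $\psi$, $K$ and $E$ no earlier than at the orders $\s^3$, $\s^4$ and
$\s^6$, respectively.

\subsection{Separation of the phase}

We now treat $\theta$ as an independent variable and solve
\begin{equation}\label{prof}
\cD\cU+A\cU=\s F(\s,\theta,\ep,\cU,\p_i\cU),\qquad \cD=\p_t+\omega\p_\theta .
\end{equation}
On each \emph{spiral} $\theta=\omega t+\vartheta$ this is \eqref{abs}. A general
solution has $t$-derivatives that grow with $\omega$. We avoid this by solving
from infinity. Let $\cB$ be the space of functions of $(t,\theta,x)$ that are
bounded with all derivatives. Let $\cC=C^\infty([0,1]\times S^1\times\Sigma)$, in
the variables $(\s,\theta,x)$.

\paragraph{Late times.}
Fix $l\ge4$ and let $\cU_{[l]}=\sum_{j\le l}\s^jU_j$. By \eqref{rec} it solves
\eqref{prof} up to an error $f$ with $\s^{-l-1}f$ bounded in $\cB$. Choose a
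smooth cutoff $\eta$ with $\eta=1$ on $(-\infty,0]$ and $\eta=0$ on $[1,\infty)$.
For large $t_1$, solve
\[
\cD W+AW=\s\big[F(\cU_{[l]}+W)-F(\cU_{[l]})\big]-\eta(t-t_1)f
\]
backwards along the spirals, with $W=0$ for $t\ge t_1+1$. While $\|W\|_3\le1$,
inequality \eqref{bw} gives
\[
\|W(t)\|_s\le C_se^{-2t}\int_t^\infty e^{2t'}e^{-(l+1)t'/2}dt'\le C_s'\s^{l+1}.
\]
So $W$ exists for $t\ge T_l$, where $T_l$ is independent of $t_1$ and $\ep$.

The operators $\p_t$ and $\p_\theta$ commute with $\cD$. Hence
$\p_t^m\p_\theta^{m'}W$ solves the linearized equation and vanishes for
$t\ge t_1+1$. Each term of its source contains a derivative of $\eta f$, or a
derivative of $W$ of lower order in $(t,\theta)$. Induction on $m+m'$ with
\eqref{bw} shows that all derivatives of $W$ are $O(\s^{l+1})$. Letting
$t_1\to\infty$ along a subsequence, we obtain a solution $\cU=\cU_{[l]}+W$ of
\eqref{prof} with the same bounds. By \eqref{uniq} and \eqref{exp}, it is
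independent of $l$, and
\begin{equation}\label{diag}
U(t,x)=\cU(t,\omega t,x).
\end{equation}

\paragraph{Early times.}
Let $T=T_4$. Equation \eqref{prof} gives $\p_\theta\cU=O(\ep)$ for $t\ge T$. By
\eqref{diag} and \eqref{close}, $\cU(T,\theta)=U^{(0)}(T)+O(\ep)$ for every
$\theta$. We compare with \eqref{first} on each spiral, using \eqref{bw} on the
fixed interval $[0,T]$. For small $\ep$ this extends $\cU$ to $t=0$, with
$\cU=U^{(0)}+O(\ep)$. The $t$- and $\theta$-derivatives are bounded at $t=T$, and
the same induction as before bounds them on $[0,T]$.

Thus $\s^{-l-1}(\cU-\cU_{[l]})$ is bounded in $\cB$ for every $l$. Since
$\p_\s=-2\s^{-1}\p_t$, we conclude:
\begin{equation}\label{smooth}
\cU\text{ is bounded in $\cC$, uniformly in $\ep$.}
\end{equation}

\paragraph{The other phases.}
Multiplied by suitable powers of $\s$, the defects of $\cU$ belong to $\cC$. They
vanish on the spiral $\vartheta=0$. This spiral meets each ray $\theta={\rm const}$
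in a sequence of points with $\s\to0$. So the defects vanish to infinite order at
$\s=0$. By section~\ref{constr}, \emph{every} spiral carries an exact solution of
\eqref{field}.

The same argument gives uniqueness. Take a second family of solutions whose
rescaled fields lie in $\cC$ and agree with ours for $\vartheta=0$. It agrees with
ours to infinite order at $\s=0$. Choose its parallel frames so that $E_a$ has the
same limit at infinity. Then \eqref{uniq} shows that the two families coincide.

\paragraph{Parity.}
Equations \eqref{sys} and \eqref{euler} are invariant under
$(\s,\theta,\chi,w)\mapsto(-\s,\theta+\pi,-\chi,-w)$. The series
$\sum\s^lU_l$ is determined by $U_0$, $\chi_1$, $\av{w_2}$ and $\av{K_4}$. Of
these, only $\av{w_2}$ could break the invariance, and it vanishes because
$w_a=\ep\s^2E_au$. The Taylor series of $\av{\s^4h}$ is therefore even in $\s$,
and $\av{\s^4h}$ is a smooth function of $\s^2=e^{-t}$.

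\subsection{Expansion in the inverse mass}

We show by induction on $J\ge1$ that
\begin{equation}\label{wkb}
\cU=\sum_{j<J}\ep^j\cU^{(j)}+O(\ep^J)\quad\text{in }\cB,
\end{equation}
with coefficients independent of $\ep$. The oscillating part and the mean of
\eqref{prof} are
\begin{gather}
\tilde\cU=\ep\,\p_\theta^{-1}\big[\s\tilde F-(\p_t+A)\tilde\cU\big],\label{osc}\\
(\p_t+A)\av\cU=\s\av F,\qquad \av\cU|_{t=0}=U(0)-\tilde\cU|_{t=\theta=0}.\label{mean}
\end{gather}
For $J=1$ take $\cU^{(0)}=U^{(0)}$. The spatial derivatives have already been
estimated, and the others follow from \eqref{osc} and \eqref{mean}.

Assume \eqref{wkb}. Then \eqref{osc} gives an expansion of $\tilde\cU$ with
remainder $O(\ep^{J+1})$. Write
$\av\cU=\sum_{j<J}\ep^j\av{\cU^{(j)}}+\ep^JR$, with $R$ bounded in $\cB$, and
Taylor expand \eqref{mean}. The coefficients of $\ep^j$ with $j<J$ must cancel,
which leaves
\[
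(\p_t+A)R=\s\mathcal LR+\s f+O(\ep\s),\qquad R(0)=R_*+O(\ep).
\]
Here $\mathcal L$ is the linearization of $\av F_{\ep=0}$ at $U^{(0)}$, and
$f\in\cB$ and $R_*$ do not depend on $\ep$. Define $\av{\cU^{(J)}}$ as the
solution of this symmetric hyperbolic problem with the two error terms omitted.
By the linear form of \eqref{fw}, it is bounded and differs from $R$ by $O(\ep)$.
Time derivatives are estimated from the equation. This completes the induction.

The expansion also holds in the stronger topology of $\cC$. Write $\cU_\ep$ to
display the parameter. Given $j$, take $J=2j+1$ and constants $c_1,\dots,c_J$
with $\sum_mc_mm^{-i}=\delta_{ij}$ for $0\le i<J$. The function
$\mathcal W_\ep=\ep^{-j}\sum_mc_m\cU_{\ep/m}$ equals $\cU^{(j)}+O(\ep^{j+1})$ in
the supremum norm. By \eqref{smooth} it is $O(\ep^{-j})$ in $\cC$. The
interpolation inequality
\[
\|f\|_{C^s}^2\le C\|f\|_{C^0}\|f\|_{C^{2s}}
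\]
gives $\mathcal W_\ep-\mathcal W_{\ep/2}=O(\ep^{1/2})$ in $\cC$. Summing over
dyadic values of $\ep$ shows that $\cU^{(j)}\in\cC$. Now for any $J$, the
remainder after $2J$ terms is $O(\ep^{2J})$ in the supremum norm and bounded in
$\cC$. Interpolating once more proves \eqref{wkb} in $\cC$.

We have proved the following result.

\begin{theorem}\label{th1}
Let the data be as in section~\ref{data}, with a reference spacetime obeying
{\rm(A)}. For all sufficiently large $M$:
\begin{enumerate}
\item The solution of \eqref{field} exists for all $t\ge0$, and $g$ is future
causally geodesically complete.
\item There are unique fields $\hat h,u,r,\hat\rho,\hat y$, smooth in
$(\s,\theta,x)\in[0,1]\times S^1\times\Sigma$, with the following property. For
every constant $\vartheta$, the fields
\[
h=\s^{-4}\hat h,\quad \phi=\ep\s^3u,\quad \rho_d=\s^6r,\quad
\rho_r=\s^8\hat\rho,\quad y^i=\s^2\hat y^i,
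\]
evaluated at $\s=e^{-t/2}$ and $\theta=\omega t+\vartheta$, solve \eqref{field}
and the fluid equations exactly, and $\vartheta=0$ gives the solution in part~1.
\item These fields have asymptotic expansions to all orders in $\ep$ in
$C^\infty([0,1]\times S^1\times\Sigma)$. The leading term is the reference
spacetime, with $u=\re(\psi^{(0)}e^{-i\theta})$ and $\psi^{(0)}$ given by
\eqref{lead}. The higher terms are determined by quadratures in $\theta$ and by
linear hyperbolic systems independent of $M$.
\item The mean $\av{\hat h}$ is a smooth function of $(e^{-t},x)\in[0,1]\times\Sigma$.
\end{enumerate}
\end{theorem}

For a Friedmann reference spacetime, \eqref{lead} is the law $a^{-3/2}$ of
\cite{fsd}. With the frequency $\omega$ it holds uniformly for all time,
backreaction included.

\section{Effective Einstein equations with the averaged Higgs field}

Theorem~\ref{th1} defines the averaged metric, the slow amplitude and the Higgs
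density without approximation:
\[
\bar g=-dt^2+\bar h,\qquad \bar h_{ij}=\av{h_{ij}},\qquad
\Psi=2\omega\av{e^{i\theta}\phi},\qquad \rho_H=\tfrac12|\Psi|^2 .
\]
By part 4, $\bar g$ has a smooth conformal boundary. By part 3, its Einstein
tensor has an expansion to all orders in $\ep$. We compute it through $\ep^2$.

Barred operators refer to $\bar g$. We write $O_j$ for a quantity whose
$\bar g$-orthonormal components are $\ep^je^{-3t}$ times functions bounded in
$\cB$. By Taylor's formula, a function with an $\ep$-expansion in $\cC$ is $O_j$
if it is $O(\ep^j)$ and vanishes to sixth order at $\s=0$. The required vanishing
below follows from the last sentence of section~\ref{infty}.

\paragraph{The oscillating parts.}
Let $\theta'=\theta-\arg\Psi$. The combinations in which it appears are smooth
also where $\Psi=0$. The first harmonic of $\phi$ is exactly
$\ep|\Psi|\cos\theta'$. By the scalar equation, the rest $\ep^2\phi_2$ obeys
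\[
(\p_\theta^2+1)\phi_2=-\tfrac12P_3\rho_H(1+\cos2\theta')+O(\ep).
\]
The equation for $K$ gives
$\omega\p_\theta k_{ab}=\frac12\rho_H\cos2\theta'\,\delta_{ab}+O(\ep)$. Together
with $\cD h=2k$ this yields
\begin{equation}\label{parts}
\begin{aligned}
\phi&=\ep|\Psi|\cos\theta'-\tfrac12\ep^2P_3\rho_H(1-\tfrac13\cos2\theta')+O_3,\\
h&=(1-\tfrac14\ep^2\rho_H\cos2\theta')\bar h+O_3,\\
\Theta&=\bar\Theta+\tfrac34\ep\rho_H\sin2\theta'+O_2 .
\end{aligned}
\end{equation}

\paragraph{The Einstein tensor.}
Expand $G_{\mu\nu}$ about $\bar g$. The terms linear in $\tilde h$ have mean zero.
Nonlinear terms are $O_3$ unless they are quadratic and carry two time
derivatives. By \eqref{parts}, the latter can be read off from the metric
$-dt^2+f(t)\,dx^2$. It has
\[
G_{00}=\frac{3\dot f^2}{4f^2},\qquad G_{0i}=0,\qquad
G_{ij}=\Big(\frac{\dot f^2}{4f}-\ddot f\Big)\delta_{ij}.
\]
Here $\av{\dot f^2}=\frac18\ep^2\rho_H^2+O_3$. Up to $O_3$, therefore,
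\begin{equation}\label{avG}
\av{G_{00}}=\bar G_{00}+\tfrac3{32}\ep^2\rho_H^2,\qquad
\av{G_{0i}}=\bar G_{0i},\qquad
\av{G_{ij}}=\bar G_{ij}+\tfrac1{32}\ep^2\rho_H^2\bar h_{ij}.
\end{equation}

\paragraph{The scalar stress.}
Put $\Phi=\ep\Psi e^{-i\omega t}$. Orthogonality of the harmonics in
\eqref{parts} gives
\begin{equation}\label{avd}
\av{\p_\mu\phi\,\p_\nu\phi}=\tfrac12\re(\p_\mu\Phi^*\p_\nu\Phi)
+\tfrac1{18}\ep^2P_3^2\rho_H^2\,\delta^0_\mu\delta^0_\nu+O_3 .
\end{equation}
The scalar equation implies the identity
$L=-\frac14\Box\phi^2+M^2(\frac12\phi P'-P)$. From \eqref{parts}, up to $O_3$,
\begin{gather*}
\av{\Box\phi^2}=\ep^2\bar\Box\rho_H-\av{(\Theta-\bar\Theta)\cD\phi^2}
=\ep^2\big(\bar\Box\rho_H+\tfrac34\rho_H^2\big),\\
M^2\av{\phi^3}=-\tfrac54\ep^2P_3\rho_H^2,\qquad M^2\av{\phi^4}=\tfrac32\ep^2\rho_H^2 .
\end{gather*}
Also $\tilde L=-\rho_H\cos2\theta'+O_1$. With $\gamma=P_4-\frac53P_3^2$ we obtain
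\begin{equation}\label{avL}
\begin{aligned}
\av L&=\ep^2\big[-\tfrac14\bar\Box\rho_H+\tfrac1{16}(\gamma-3)\rho_H^2\big]+O_3,\\
\av{Lh_{ij}}&=\big(\av L+\tfrac18\ep^2\rho_H^2\big)\bar h_{ij}+O_3 .
\end{aligned}
\end{equation}

\paragraph{The amplitude.}
Take the first harmonic of $-\Box\phi+M^2P'=0$. The operator $-\bar\Box+M^2$
contributes $-2i\dot\Psi-i\bar\Theta\Psi+\ep(\frac94-\bar\Box)\Psi$. The term
$(\Theta-\bar\Theta)\cD\phi$ contributes $-\frac38\ep\rho_H\Psi$, and the
nonlinear part of $P'$ contributes $\frac14\ep\gamma\rho_H\Psi$. All other terms
are $O_2$.

\paragraph{The particle current.}
Suppose that there is no radiation, and let $\delta=\p/\p\vartheta$ act along the
circle of solutions. The first variation formula and \eqref{field} give
\[
\delta\big[\sqrt{-g}\,(\tfrac12R-3+L)\big]
=-\tfrac12\sqrt{-g}\,\rho_d\,\delta g_{00}+\p_\mu(\sqrt{-g}\,j^\mu),
\]
where
\[
j^\mu=-\p^\mu\phi\,\delta\phi
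+\tfrac12(g^{\mu\alpha}g^{\nu\beta}-g^{\mu\nu}g^{\alpha\beta})
\nabla_\nu\delta g_{\alpha\beta}.
\]
Now $\delta g_{00}=0$, and the left side has mean zero by periodicity. So the
current defined by $\sqrt{-\bar g}\,J^\mu=\omega\av{\sqrt{-g}\,j^\mu}$ is exactly
conserved. Its gravitational part is $O_2$, because the terms linear in
$\tilde h$ average out. Its scalar part gives $J^0=\rho_H+O_2$, because the
amplitude equation implies $\im(\Psi^*\dot\Psi)=O_1$.

Inserting \eqref{avG}, \eqref{avd} and \eqref{avL} into the mean of
\eqref{field}, we arrive at the effective equations.

\begin{theorem}\label{th2}
Under the assumptions of Theorem~\ref{th1}, let
$c_*=\frac1{16}(P_4-\frac53P_3^2)-\frac3{32}$. Then on all of
$[0,\infty)\times\Sigma$,
\begin{align}
\bar G_{\mu\nu}+3\bar g_{\mu\nu}
&=\av{T^m_{\mu\nu}}+\tfrac12\re(\p_\mu\Phi^*\p_\nu\Phi)\nonumber\\
&\quad+\ep^2\Big[\big(c_*\rho_H^2-\tfrac14\bar\Box\rho_H\big)\bar g_{\mu\nu}
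+\tfrac1{18}P_3^2\rho_H^2\,\delta^0_\mu\delta^0_\nu\Big]+O_3,\label{eff}\\
2i\dot\Psi+i\bar\Theta\Psi&=\ep\big(\tfrac94-\bar\Box+4c_*\rho_H\big)\Psi+O_2 .
\end{align}
The remainders $O_j$ and each of their derivatives are bounded by a constant
times $M^{-j}e^{-3t}$. If there is no radiation, then
$\bar\nabla_\mu J^\mu=0$ holds exactly, with $J^0=\rho_H+O_2$.
\end{theorem}

For the Higgs field, $c_*=-\frac12\beta^2-\frac3{32}$ and
$\frac1{18}P_3^2=\frac12\beta^2$. Let $\xi_0=\beta\ep|\Psi|$ be the leading
amplitude of $\xi$. The consequences are as follows.
\begin{itemize}
\item At leading order the background is dust of density
$\rho_H=\omega^2\xi_0^2/2\beta^2$. The contribution $-M^2\xi_0^2/8$ to the
cosmological constant found in \cite{fsd} would be of the same order, and it does
not occur. This is also true for the averaged Jordan metric, since
$\av{g_J}=\bar g+O_2$. The averaging in \cite{fsd} holds $g_J$ fixed, whereas
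$g_J$ oscillates at first order in $\xi_0$.

\item The mean gravitational coupling is lowered. By \eqref{parts},
$\av{e^{-s\beta\phi}}=1+\frac14s(s-3)\xi_0^2+O_3$. Averaging in Jordan proper
time, $e^{-\beta\phi/2}dt$, gives
\[
\Big\langle\frac\G{1+\xi}\Big\rangle_{\!J}
=\G_*\frac{\av{e^{-3\beta\phi/2}}}{\av{e^{-\beta\phi/2}}}
=\G_*\big(1-\tfrac14\xi_0^2\big)+O_3 .
\]
This replaces $\G/\sqrt{1-\xi_0^2}$ in \cite{fsd}. The sign changes because
backreaction shifts the centre of the oscillation.

\item Stresses first appear at order $1/M^2$. They consist of gradient terms and
of a self-interaction, of which the part $-\frac3{32}$ in $c_*$ is gravitational.
In a flat Friedmann model the pressure is
\[
\ep^2\big[(\tfrac38+c_*)\rho_H^2+\tfrac38\rho_H(\rho_d+\tfrac43\rho_r)\big]+O_3 .
\]
For a free field without other matter its leading term is
$9\rho_H^2/32M^2$. An induced pressure of this kind was found formally in
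\cite{snk}.

\item Without radiation, the particle number $\omega\int_\Sigma J^0dV_{\bar h}$ is
constant with no remainder, although the field is real and its potential is not
even.
\end{itemize}

The constants depend on the reference spacetime and on the family of data, and
convergence of the series in $1/M$ is not asserted. Condition (A) excludes
$\Lambda=0$ and the formation of caustics. Virialized galactic halos, which
motivated \cite{fsd}, therefore lie outside these results.

\end{document}
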